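\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\Pp}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
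\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\rank}{rank}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}

\title[Local embeddability and lattices of higher rank]{On local embeddability into $C^*(\F_\infty)$ for lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any lattice in a product of semisimple groups over local fields, of total rank at least two. We prove that $C^*(\Gamma)$ does not locally embed into $C^*(\F_\infty)$. In particular it fails the local lifting property (LLP), which answers a question of Fournier-Facio and Willett. The same holds for all lattices in $F_4^{-20}$ and for the non-uniform lattices in $\Sp(n,1)$, $n\ge3$. We also show that the LLP fails for every group that is measure equivalent to a product of two nonamenable groups.
\end{abstract}
\maketitle

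\section{Introduction}

The full $C^*$-algebras of free groups and of amenable groups have Kirchberg's local lifting property (LLP) \cite{Kirchberg}. A weaker property, local embeddability into $C^*(\F_\infty)$, goes back to Junge and Pisier \cite{JP} and has been developed by Roydor \cite{Roydor} as a counterpart of QWEP. We show that both properties fail for every lattice of higher rank.

We begin with the relevant invariant. For a $C^*$-algebra $A$, put
\[
d_f(A)=\sup_E\,\inf_T\,\|T\|_{\cb}\|T^{-1}\|_{\cb},
\]
where $E$ runs over the finite-dimensional subspaces of $A$, and $T$ over the linear isomorphisms from $E$ onto subspaces of $C^*(\F_\infty)$. One says that $A$ \emph{locally embeds into $C^*(\F_\infty)$} when $d_f(A)=1$. The LLP implies this, and so does exactness.

After Thom's first examples \cite{Thom}, Ioana, Spaas and Wiersma \cite{ISW} disproved the LLP for $\Z^2\rtimes\SL_2(\Z)$ and $\SL_3(\Z)$. Roydor \cite[Theorem~4.3]{Roydor} strengthened this to $d_f(C^*(\Gamma))=\infty$ for these two groups. Very recently, Roydor \cite{RoydorProd} and Ioana \cite{Ioana} showed that $C^*(\F_2\times\F_2)$ fails the LLP (see also \cite{Ma}), and \cite{RoydorProd} gives $d_f=\infty$ as well. These conclusions pass to any group containing one of the examples. Many higher rank lattices contain none of them, for instance $\SL_2(\Z[1/p])$ and the lattices in $\SL_3(\Q_p)$. Whether higher rank arithmetic groups always fail the LLP is asked in \cite[after Question~1.10]{FFW}. Our main result, Theorem~\ref{thm:main}, is that
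\[
d_f(C^*(\Gamma))=\infty\quad\text{for every lattice }\ \Gamma<\prod_j\mathbf G_j(k_j)
\ \text{ with }\ \sum_j\rank_{k_j}\mathbf G_j\ge2 .
\]
Here the $\mathbf G_j$ are connected semisimple groups over local fields $k_j$ of any characteristic. The lattice may be uniform or not, and irreducible or not.

The obstructions will come from subgroups of the ambient locally compact group, rather than from subgroups of $\Gamma$. They have to be transported through von Neumann algebras that are known to be QWEP, and this is the main constraint. Section~\ref{sec:lifting} sets up the lifting argument. In Section~\ref{sec:commuting} we treat two commuting nonamenable subgroups (Theorem~\ref{thm:commuting}). The obstruction there is new, and it involves only crossed products by a free group. It also determines exactly when a direct product has the LLP (Corollary~\ref{cor:commuting}). Section~\ref{sec:affine} treats the subgroup $k^2\rtimes\SL_2(k)$, and Section~\ref{sec:lattices} combines the two cases.

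In Section~\ref{sec:rankone} we turn to amalgams of Kazhdan groups and deduce the result for several families of lattices of rank one (Theorem~\ref{thm:rankone}). We do not settle whether \emph{every} infinite Kazhdan group fails the LLP; see Remark~\ref{rem:open}.

We shall use two known facts about $d_f$. The first is \cite[Proposition~1.1]{Roydor}. The second follows from \cite[Theorem~2.1(iv)]{Roydor} and \cite[Corollary~9.47]{Pisier}.

\begin{proposition}\label{prop:known}
Let $A\subset\B(H)$ be a unital $C^*$-algebra.
\begin{enumerate}
\item Either $d_f(A)=1$ or $d_f(A)=\infty$.
\item Suppose that $d_f(A)=1$, and let $\Phi:\B(H)\to D/I$ be a u.c.p.\ map into a quotient of a unital $C^*$-algebra $D$. Then $\Phi|_E$ has a u.c.p.\ lifting $E\to D$ for every finite-dimensional operator system $E\subset A$.
\end{enumerate}
\end{proposition}

\section{Amenable traces and lifting to QWEP algebras}\label{sec:lifting}

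Throughout, $\Gamma$ is a countable group. We write $u_g$ for the canonical unitaries of $C^*(\Gamma)$, $\tau_\Gamma$ for its canonical trace, and $\lambda$ for the regular representation, which generates $L\Gamma$. Inner products are linear in the first variable, and $\omega$ is a free ultrafilter on $\mathbb N$.

The group $\Gamma$ has the \emph{factorization property} if $\tau_\Gamma$ is an amenable trace on $C^*(\Gamma)$. Equivalently, the functional $u_g\otimes u_h\mapsto\delta_{g,h}$ is contractive for the minimal tensor norm \cite[Theorem~3.1.6]{Brown}. Residually finite groups have this property. It passes to subgroups, and it can be tested on finitely generated subgroups.

\begin{definition}
We say that $\Gamma$ \emph{satisfies \textup{(L)}} if $C^*(\Gamma)$ has the LLP, or if $\Gamma$ has the factorization property and $d_f(C^*(\Gamma))=1$.
\end{definition}

Thus, if $\Gamma$ does not satisfy (L), then $C^*(\Gamma)$ fails the LLP. If moreover $\Gamma$ has the factorization property, then $d_f(C^*(\Gamma))=\infty$. Condition (L) passes to subgroups, since the LLP does \cite[Remark~1.2]{ISW}.

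The next statement combines \cite[Corollary~1.7]{ISW} with the amenable trace argument of \cite[Proposition~4.2]{Roydor}. We need it for maps that are not multiplicative.

\begin{proposition}\label{prop:lift}
Suppose that $\Gamma$ satisfies \textup{(L)}. Let $(M_n,\tau_n)$ be QWEP tracial von Neumann algebras with tracial ultraproduct $(\M,\tau_\omega)$. Let $\Phi:C^*(\Gamma)\to\M$ be u.c.p.\ with $\tau_\omega\Phi=\tau_\Gamma$. Then for every finite $F\subset\Gamma$ there are u.c.p.\ maps $\varphi_n:C^*(\Gamma)\to M_n$ such that $(\varphi_n(u_g))_n$ represents $\Phi(u_g)$ for all $g\in F$.
\end{proposition}

\begin{proof}
Write $M_n$ as a quotient of a unital $C^*$-algebra $W_n$ with the WEP. Then $\M$ is a quotient of $\prod_nW_n$. Let $E$ be the operator system spanned by the $u_g$, $g\in F$. We claim that $\Phi|_E$ has a u.c.p.\ lifting to $\prod_nW_n$.

This is clear under the LLP. In the other case, let $z$ be the central projection with $zC^*(\Gamma)^{**}=L\Gamma$. The normal extension of $\Phi$ to the bidual annihilates $1-z$, because $\tau_\Gamma(1-z)=0$ and $\tau_\omega$ is faithful. Hence $\Phi=\Psi\lambda$ for a u.c.p.\ map $\Psi:L\Gamma\to\M$. Represent $C^*(\Gamma)$ faithfully in $\B(H)$. As $\tau_\Gamma$ is amenable, $\lambda$ extends to a u.c.p.\ map $\B(H)\to L\Gamma$ \cite[Theorem~3.1.6]{Brown}. Proposition~\ref{prop:known}(ii) now proves the claim.

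By the WEP and Arveson's theorem, each coordinate $E\to W_n$ of the lifting extends to a u.c.p.\ map $C^*(\Gamma)\to W_n^{**}$. Compose it with the normal extension $W_n^{**}\to M_n$ of the quotient map.
\end{proof}

As in \cite{ISW}, liftings will be used through their dilations. Let $(M,\Tr)$ be semifinite with separable predual, let $p\in M$ be a projection of finite trace, and let $\varphi:C^*(\Gamma)\to pMp$ be u.c.p. Apply Stinespring's construction to $\varphi$ acting on $L^2(M)$. This gives a separable Hilbert space $\K$, a unitary representation $\pi$ of $\Gamma$ on $\K$, a commuting normal right action of $M$, and a vector $\xi\in\K$ with
\begin{equation}\label{eq:dilation}
\langle\pi(g)\xi a,\xi\rangle=\Tr(\varphi(u_g)a)\qquad(g\in\Gamma,\ a\in M).
\end{equation}
When $M$ is finite we take $p=1$.

Our QWEP algebras come from the following lemma, in which all preduals are separable.

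\begin{lemma}\label{lem:qwep}
\leavevmode
\begin{enumerate}
\item The free product of finitely many QWEP tracial von Neumann algebras, amalgamated over an injective subalgebra, is QWEP.
\item Let a finitely generated free group $\Lambda$ act on an injective von Neumann algebra $B$, preserving a faithful normal semifinite trace. Then $B\rtimes\Lambda$ and its corners are QWEP.
\end{enumerate}
\end{lemma}

\begin{proof}
For tracial algebras, QWEP is equivalent to Connes embeddability \cite{Kirchberg}, so (i) is \cite[Corollary~4.5]{BDJ}.

For (ii), let $s$ range over a basis of $\Lambda$. The algebras $M_s=B\rtimes\langle s\rangle$ are injective and free over $B$. Choose projections $q_j\in B$ of finite trace increasing to $1$. The corners $q_jM_sq_j$ are free over $q_jBq_j$, so by (i) they generate a QWEP algebra $N_j$. The $N_j$ increase, and their union is weakly dense in $B\rtimes\Lambda$. Finally, QWEP passes to weak closures of increasing unions and to corners \cite[Proposition~4.1]{Ozawa}.
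\end{proof}

\section{Commuting nonamenable subgroups}\label{sec:commuting}

In this section $\Lambda=\Lambda_1*\Lambda_2$, where $\Lambda_i$ is free on a two-element set $S_i$, and $S=S_1\sqcup S_2$. The obstruction is the following property of positive definite functions on $\Lambda$. What matters is that the constant does not depend on the index of $P$.

\begin{lemma}\label{lem:key}
There is $\varepsilon_0>0$ with the following property. Let $P$ and $K$ be normal subgroups of $\Lambda$, where $P$ has finite index and $K$ contains $[P\cap\Lambda_1,P\cap\Lambda_2]$. Let $\phi$ be a positive definite function on $\Lambda$ with $\phi(e)=1$ and $\phi=0$ on $K\setminus\{e\}$. Then $\Ree\phi(s)\le1-\varepsilon_0$ for some $s\in S$.
\end{lemma}

\begin{proof}
Write $\phi(w)=\langle\sigma(w)\xi,\xi\rangle$, and put $q=[\Lambda:P]$ and $P_i=P\cap\Lambda_i$. Let $\mu_i$ be the uniform probability on $S_i\cup S_i^{-1}$, and let $\varrho=\|\lambda(\mu_i)\|=\sqrt3/2$.

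The vectors $\sigma(w)\xi$, $w\in K$, are orthonormal. By Bessel's inequality, the sum of $|\phi|^2$ over any coset of $K$ is at most $1$. Fix $v\in P_2\setminus\{e\}$. The elements $h^{-1}vh$, $h\in\Lambda_1$, are distinct, and the coset $h^{-1}vhK$ depends only on $P_1h$. Therefore
\begin{equation}\label{eq:bessel}
\sum_{h\in\Lambda_1}|\phi(h^{-1}vh)|^2\le q\qquad(v\in P_2\setminus\{e\}).
\end{equation}

For $k\ge0$, write $\mu_2^{*k}=\sum_j\beta_j$, where the $\beta_j$ are its restrictions to the left cosets of $P_2$ in $\Lambda_2$. There are at most $q$ of them, so for every vector $\eta$,
\[
\|\sigma(\mu_2)^k\eta\|^2\le q\sum_j\|\sigma(\beta_j)\eta\|^2
=q\sum_{v\in P_2}\mu_2^{*2k}(v)\langle\sigma(v)\eta,\eta\rangle .
\]
Let $T$ be the spectral projection of $\sigma(\mu_2)$ for $[\sqrt\varrho,1]$, so that $\|T\eta\|^2\le\varrho^{-k}\|\sigma(\mu_2)^k\eta\|^2$. Put $f(h)=\|T\sigma(h)\xi\|^2$ for $h\in\Lambda_1$. Since $\mu_2^{*2k}(e)\le\varrho^{2k}$, we obtain
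\[
f(h)\le q\varrho^{k}+q\varrho^{-k}R_k(h),\qquad
R_k(h)=\sum_{v\in P_2\setminus\{e\}}\mu_2^{*2k}(v)\,|\phi(h^{-1}vh)| .
\]
By \eqref{eq:bessel}, $R_k$ has norm at most $\sqrt q$ in $\ell_2(\Lambda_1)$. If $f(h)>2q\varrho^k$, then $R_k(h)>\varrho^{2k}$, and this happens for at most $q\varrho^{-4k}$ elements $h$. As $f\le1$, it follows that
\[
\sum_{h\in\Lambda_1}f(h)^5\le\sum_{k\ge0}(2q\varrho^k)^5\,q\varrho^{-4(k+1)}<\infty .
\]

We now pass to a tensor power, as in \cite{CHH}. The coefficient
\[
\psi(h)=\langle\sigma^{\otimes5}(h)\xi^{\otimes5},(T\xi)^{\otimes5}\rangle\qquad(h\in\Lambda_1)
\]
satisfies $|\psi|^2\le f^5$, so it lies in $\ell_2(\Lambda_1)$. The corresponding functional on $C^*(\Lambda_1)$ is bounded by $a\mapsto\|\psi\|_2\|\lambda(a)\delta_e\|$, and therefore vanishes on $\ker\lambda$. Let $\theta(x)=\max\{0,(x-\varrho)/(1-\varrho)\}$. Then $\lambda(\theta(\mu_1))=0$, whence
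\begin{equation}\label{eq:zero}
\bigl\langle\theta(\sigma^{\otimes5}(\mu_1))\xi^{\otimes5},(T\xi)^{\otimes5}\bigr\rangle=0 .
\end{equation}
The index $q$ no longer appears. Suppose that $\Ree\phi(s)>1-\varepsilon$ for all $s\in S$. Using $|1-\theta(x)|\le|1-x|/(1-\varrho)$ for the second estimate, we get
\[
\|\xi-T\xi\|^2\le\frac{\varepsilon}{1-\sqrt\varrho},\qquad
\|\xi^{\otimes5}-\theta(\sigma^{\otimes5}(\mu_1))\xi^{\otimes5}\|\le\frac{5\sqrt{2\varepsilon}}{1-\varrho}.
\]
This contradicts \eqref{eq:zero} once $\varepsilon$ is smaller than an absolute constant.
\end{proof}

\begin{theorem}\label{thm:commuting}
Let $H=H_1\times H_2$ be a countable group acting on a standard probability space $(Z,\zeta)$ and preserving the measure. Let $\alpha:H\times Z\to\Gamma$ be a measurable cocycle, and let $\kappa$ be the representation of $H$ on $L^2(Z\times\Gamma)$ given by the action $h(z,g)=(hz,\alpha(h,z)g)$. If neither $\kappa|_{H_1}$ nor $\kappa|_{H_2}$ has almost invariant vectors, then $\Gamma$ does not satisfy \textup{(L)}.
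\end{theorem}

\begin{proof}
Put $\varepsilon=\varepsilon_0/5$, and choose $0<r<1/7$ with $8r/(1-7r)<\varepsilon$. Taking convolution powers, we find finitely supported symmetric probabilities $\nu_i$ on $H_i$ with $\|\kappa(\nu_i)\|\le r$. Write $\nu_s=\nu_i$ for $s\in S_i$.

We first construct a nearly injective cocycle from $\Lambda$ to $\Gamma$. Let
\[
(Y,m)=\prod_{(s,w)\in S\times\Lambda}(\operatorname{supp}\nu_s,\nu_s),\qquad (wy)(s,w')=y(s,w'w).
\]
As $\Lambda$ is free, there is a unique cocycle $\ell:\Lambda\times Y\to H$ with $\ell(s,y)=y(s,e)$ for $s\in S$. On $X=Y\times Z$, with the probability $\Pp=m\otimes\zeta$, define an action and a cocycle by
\[
w(y,z)=(wy,\ell(w,y)z),\qquad c(w,(y,z))=\alpha(\ell(w,y),z)\in\Gamma .
\]
If $w$ has reduced length $|w|$, then $\ell(w,\cdot)$ is a product of $|w|$ independent random elements, each with law $\nu_1$ or $\nu_2$. Hence
\[
\Pp\{c(w,\cdot)=e\}=\int_Y\langle\kappa(\ell(w,y))\one_{Z\times\{e\}},\one_{Z\times\{e\}}\rangle\,dm(y)\le r^{|w|}.
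\]
There are $8\cdot7^{j-1}$ words of length $j$. So the set
\[
A=\{x\in X:c(w,x)\ne e\text{ for all }w\ne e\}
\]
has $\Pp(A)>1-\varepsilon$.

This yields a u.c.p.\ map from $C^*(\Gamma)$ to $M=L^\infty(X,\Pp)\rtimes\Lambda$. Denote the canonical unitaries of $M$ by $v_w$ and its trace by $\tau$. Put $p=\one_A$ and $e_{w,g}=\one_{\{c(w,\cdot)=g\}}$. We represent $M$ on $L^2(X;\ell_2\Lambda)$ so that, on the fibre over $x$, one has $v_w\delta_{w'}=\delta_{ww'}$ and $f\delta_{w'}=f(w'x)\delta_{w'}$. If $wx\in A$ and $c(w,x)=c(w',x)$, then $c(w'w^{-1},wx)=e$, so $w=w'$. Thus
\[
U_x\delta_w=\one_A(wx)\,\delta_{c(w,x)}
\]
defines a decomposable partial isometry $U:L^2(X;\ell_2\Lambda)\to L^2(X;\ell_2\Gamma)$. The cocycle identity gives
\[
b_g:=U^*(1\otimes\lambda(g))U=\sum_{w\in\Lambda}p\,v_we_{w,g}\,p\in M .
\]
The sum converges strongly, its terms being partial isometries with orthogonal initial spaces and orthogonal final spaces. Since $b_e=p$, the formula $\Phi_0(u_g)=b_g+\delta_{g,e}(1-p)$ defines a u.c.p.\ map $\Phi_0:C^*(\Gamma)\to M$. It satisfies $\tau\Phi_0=\tau_\Gamma$, and for $s\in S$,
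\begin{equation}\label{eq:pairing}
\tau(\Phi_0(u_g)e_{s,g}v_s^*)=\Pp\{x\in A\cap s^{-1}A:c(s,x)=g\}.
\end{equation}

Next we replace the random labels by periodic ones. Let $(P_n)$ be a decreasing sequence of finite index normal subgroups of $\Lambda$ with trivial intersection. The set $Y_n$ of $P_n$-fixed points of $Y$ is a product indexed by $S\times\Lambda/P_n$. Give it the product measure $m_n$ of the $\nu_s$. This measure is $\Lambda$-invariant, and it agrees with $m$ on any given cylinder set for large $n$. Put
\[
M_n=L^\infty(X,m_n\otimes\zeta)\rtimes\Lambda,
\]
which is QWEP by Lemma~\ref{lem:qwep}.

The locally constant functions $Y\to L^\infty(Z)$ form a $\Lambda$-invariant $*$-algebra containing every $e_{w,g}$. Its algebraic crossed product by $\Lambda$ is weakly dense in $M$ and maps to each $M_n$. Each of its elements $a$ is uniformly bounded in the $M_n$ and satisfies $\tau_n(a)=\tau(a)$ for large $n$. So $a\mapsto(a)_n$ extends to a trace-preserving embedding $\iota$ of $M$ into the ultraproduct of the $M_n$.

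Periodicity creates relations. The set
\[
K_n=\{w\in P_n:\ell(w,y)=e\text{ for all }y\in Y_n\}
\]
is a normal subgroup of $\Lambda$. For $y\in Y_n$, the map $\ell(\cdot,y)$ is a homomorphism on $P_n$ and sends $P_n\cap\Lambda_i$ into $H_i$. Hence $K_n$ contains $[P_n\cap\Lambda_1,P_n\cap\Lambda_2]$. Moreover, $e_{w,e}=1$ in $M_n$ for all $w\in K_n$.

Suppose now that $\Gamma$ satisfies (L). Choose a finite $F\subset\Gamma$ with $\Pp\{c(s,\cdot)\notin F\}<\varepsilon$ for all $s\in S$. Apply Proposition~\ref{prop:lift} to $\iota\Phi_0$ and $F$, and let $(\K_n,\pi_n,\xi_n)$ be the dilation \eqref{eq:dilation} of $\varphi_n$. By the cocycle identity,
\[
\sigma_n(w)\eta=\sum_{g\in\Gamma}\pi_n(g)\,\eta\,e_{w,g}v_w^*
\]
is a unitary representation of $\Lambda$ on $\K_n$. Consequently the function
\[
\phi_n(w)=\langle\sigma_n(w)\xi_n,\xi_n\rangle=\sum_{g\in\Gamma}\tau_n(\varphi_n(u_g)e_{w,g}v_w^*)
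\]
is positive definite, with $\phi_n(e)=1$. For $w\in K_n\setminus\{e\}$ it equals $\tau_n(v_w^*)=0$.

Let $s\in S$. In the sum for $\phi_n(s)$, the term indexed by $g$ has modulus at most $\tau_n(e_{s,g})$. So the terms with $g\notin F$ contribute less than $\varepsilon$ for large $n$. The terms with $g\in F$ converge along $\omega$ to \eqref{eq:pairing}. Therefore
\[
\lim_\omega\Ree\phi_n(s)\ge\Pp(A\cap s^{-1}A)-2\varepsilon\ge1-4\varepsilon>1-\varepsilon_0
\qquad(s\in S).
\]
This contradicts Lemma~\ref{lem:key}.
\end{proof}

\begin{corollary}\label{cor:commuting}
The group $\Gamma$ does not satisfy \textup{(L)} in either of the following cases.
\begin{enumerate}
\item $\Gamma$ is a lattice in a locally compact second countable group $G$ that has two commuting closed nonamenable subgroups.
\item $\Gamma$ is measure equivalent to a product of two nonamenable groups.
\end{enumerate}
In particular, for countable groups $\Gamma_1$ and $\Gamma_2$, the algebra $C^*(\Gamma_1\times\Gamma_2)$ has the LLP if and only if one factor is amenable and the full $C^*$-algebra of the other has the LLP.
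\end{corollary}

\begin{proof}
(i) Let $L_1,L_2$ be the two subgroups. By Reiter's criterion for finite sets, $L_i$ has a finitely generated subgroup $H_i$ with no almost invariant vectors in $L^2(L_i)$. The same holds in $L^2(G)$, which is a multiple of $L^2(L_i)$ as a representation of $L_i$. Let $H_1\times H_2$ act on $G$ by left translations. A Borel fundamental domain identifies $G$ with $G/\Gamma\times\Gamma$, and the action then has the form required in Theorem~\ref{thm:commuting}.

(ii) Replace $G$ by a measure equivalence coupling. Then $\kappa$ is a multiple of the regular representation of the product.

For the last assertion, recall that the LLP passes to subgroups and to tensor products with nuclear $C^*$-algebras \cite{Kirchberg}.
\end{proof}

\begin{remark}
For $\Gamma=\F_2\times\F_2$ this gives a new proof of the non-embeddability and the failure of the LLP obtained in \cite{RoydorProd,Ioana}, without quantum expanders or standard forms. For direct products, those papers need a nonabelian free subgroup in each factor. Our random labels are in the spirit of the measurable free subgroups of Gaboriau and Lyons \cite{GL}, whose theorem we do not use. The role of the commutation relation in \eqref{eq:bessel} is reminiscent of Popa's spectral gap argument \cite{Popa}.
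\end{remark}

\section{Affine subgroups}\label{sec:affine}

Groups of type $A_2$ have no pair of commuting closed nonamenable subgroups. For them we adapt the method of twisted crossed products from \cite[Theorem~C]{ISW}. We use an action with an infinite invariant measure, and multipliers for which the twisted algebras can be shown to be QWEP.

Let $k$ be a local field and $V=k^2$. By the ping-pong lemma, $\SL_2(k)$ has a discrete subgroup $\Lambda$ that is free on three hyperbolic elements $s_1,s_2,s_3$ with pairwise disjoint sets of fixed points in $\Pp^1(k)$. Put $L=V\rtimes\Lambda$. For $\chi\in\widehat V$, freeness gives a unique family $(\chi_w)_{w\in\Lambda}$ in $\widehat V$ such that
\[
\chi_{ww'}=(\chi_w\circ w')\,\chi_{w'},\qquad \chi_{s_1}=\chi_{s_2}=1,\qquad\chi_{s_3}=\chi .
\]
Then
\[
\vartheta_\chi\bigl((a,w),(a',w')\bigr)=\chi_w(a')
\]
is a continuous normalized $2$-cocycle on $L$. It is trivial on $V\times V$, and it tends pointwise to $1$ as $\chi\to1$. A \emph{$\vartheta_\chi$-representation} is a weakly measurable map $\sigma$ from $L$ to the unitary group of a separable Hilbert space, with $\sigma(l)\sigma(l')=\vartheta_\chi(l,l')\sigma(ll')$.

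The following is a variant of the classical proof of relative property $(T)$; see \cite[Section~1.4]{BHV}.

\begin{lemma}\label{lem:affine}
There is $\delta>0$ such that $\max_j\|\sigma(s_j)\eta-\eta\|\ge\delta\|\eta\|$ for every $\chi\ne1$, every $\vartheta_\chi$-representation $\sigma$, and every vector $\eta$.
\end{lemma}

\begin{proof}
Otherwise there are characters $\chi^{(n)}\ne1$, corresponding representations $\sigma_n$, and unit vectors $\eta_n$ that are asymptotically invariant under $s_1,s_2,s_3$. The restriction $\sigma_n|_V$ is a measurable unitary representation, hence continuous. Let $\mu_n$ be the spectral measure of $\eta_n$ on $\widehat V$. We have
\[
\sigma_n(w)\sigma_n(a)\sigma_n(w)^*=\chi^{(n)}_w(a)\,\sigma_n(wa)\qquad(a\in V,\ w\in\Lambda).
\]
So $\mu_n$ is asymptotically invariant, in total variation, under the three maps $\psi\mapsto\chi^{(n)}_{s_j}\cdot(\psi\circ s_j)$.

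For $j=1,2$ these maps are linear on $\widehat V\cong k^2$. They preserve no nonzero finite measure on the projective line, since a finite measure invariant under a hyperbolic element is carried by its fixed points. Push $\mu_n|_{\widehat V\setminus\{1\}}$ to the projective line and take weak$^*$ limits. This shows that $\mu_n(\{1\})\to1$. The third map sends $1$ to $\chi^{(n)}\ne1$, so also $\mu_n(\{\chi^{(n)}\})\to1$, which is absurd.
\end{proof}

\begin{theorem}\label{thm:affine}
Let $G$ be a locally compact second countable group with a closed subgroup isomorphic to $k^2\rtimes\SL_2(k)$, for some local field $k$. Then no lattice $\Gamma$ in $G$ satisfies \textup{(L)}.
\end{theorem}

\begin{proof}
View $L$ as a closed subgroup of $G$. Both groups are unimodular, so $\Omega=G/L$ has a $G$-invariant $\sigma$-finite measure $m$. Fix a Borel section $\varsigma:\Omega\to G$, and consider the cocycle
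\[
\beta(g,y)=\varsigma(gy)^{-1}g\,\varsigma(y)\in L\qquad(g\in\Gamma,\ y\in\Omega).
\]
Choose characters $\chi^{(n)}\ne1$ tending to $1$, and put
\[
\vartheta_n=\vartheta_{\chi^{(n)}},\qquad
\theta_n(g,h,y)=\vartheta_n\bigl(\beta(g,hy),\beta(h,y)\bigr).
\]
Let $M_n$ be the twisted crossed product generated by $L^\infty(\Omega)$ and unitaries $v_g$, $g\in\Gamma$, with
\[
v_gfv_g^*=f\circ g^{-1},\qquad v_gv_h=v_{gh}\,\overline{\theta_n(g,h,\cdot)},\qquad
\Tr(v_gf)=\delta_{g,e}\int f\,dm .
\]
We compute phases in the central extension of $L$ by $\mathbb T$ in which $[l][l']=\vartheta_n(l,l')[ll']$.

We first show that $M_n$ is QWEP. Let $\beta_0$ be the $\Lambda$-component of $\beta$, and let $\Gamma$ act on $\Omega\times\Lambda$ by $g(y,w)=(gy,\beta_0(g,y)w)$. The map $(y,w)\mapsto\varsigma(y)wV$ identifies this with the action of $\Gamma$ on $G/V$. That action is amenable, because $V$ is amenable \cite[Corollary~4.3.7]{Zimmer}.

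Regard $\theta_n$ as a $2$-cocycle for this action, independent of $w$. The element $[\beta_0(g,y)w]^{-1}[\beta(g,y)][w]$ has the form $t(g,y,w)[a]$ with $t(g,y,w)\in\mathbb T$ and $a\in V$. Since $a\mapsto[a]$ is multiplicative on $V$, the cocycle $\theta_n$ is the coboundary of $t$. So the twisted crossed product
\[
B_n=L^\infty(\Omega\times\Lambda)\rtimes_{\overline{\theta_n}}\Gamma
\]
is isomorphic to $L^\infty(G/V)\rtimes\Gamma$, which is injective \cite{AD}.

The translations $(y,w')\mapsto(y,w'w^{-1})$ give a trace-preserving action of $\Lambda$ on $B_n$ that fixes each $v_g$. Let $r_w\in B_n\rtimes\Lambda$ be the implementing unitaries, and put $q=\one_{\Omega\times\{e\}}$. The elements
\[
\sum_{w\in\Lambda}r_wv_g\one_{\{\beta_0(g,\cdot)=w\}}\,q\qquad(g\in\Gamma)
\]
are unitaries of the corner $q(B_n\rtimes\Lambda)q$, and they generate it together with $L^\infty(\Omega)q$. They satisfy the relations and the trace formula that define $M_n$. Thus $M_n$ is isomorphic to this corner, and Lemma~\ref{lem:qwep} applies.

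Next we relate $\Omega$ to the action of $L$ on $\Gamma\backslash G$. Let $D$ be a Borel set with $G=\bigsqcup_{g\in\Gamma}gD$, and normalize Haar measure by $|D|=1$. For $l\in L$ and $x\in D$, define $\gamma(l,x)\in\Gamma$ by
\[
l\cdot x:=\gamma(l,x)\,x\,l^{-1}\in D .
\]
This is a measure-preserving action of $L$ on $D$, and $\gamma$ is a cocycle. Write $\bar x=xL$ and $x=\varsigma(\bar x)b(x)$ with $b(x)\in L$. Then
\[
\overline{l\cdot x}=\gamma(l,x)\bar x,\qquad \beta(\gamma(l,x),\bar x)=b(l\cdot x)\,l\,b(x)^{-1}.
\]
Define $z_n(l,x)\in\mathbb T$ by
\[
[b(l\cdot x)]\,[l]\,[b(x)]^{-1}=z_n(l,x)\,[\beta(\gamma(l,x),\bar x)] .
\]
Then $z_n\to1$ pointwise. Multiplying two such identities gives
\begin{equation}\label{eq:phase}
z_n(l,l'\cdot x)\,z_n(l',x)\,\theta_n\bigl(\gamma(l,l'\cdot x),\gamma(l',x),\bar x\bigr)
=\vartheta_n(l,l')\,z_n(ll',x).
\end{equation}
Fix $\varepsilon>0$ with $4\varepsilon<\delta^2(1-\varepsilon)$. Choose $\Omega_0\subset\Omega$ of finite measure and a finite $F\subset\Gamma$, so large that the set
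\[
D_0=\{x\in D:\ \bar x\in\Omega_0,\ \overline{s_j\cdot x}\in\Omega_0,\ \gamma(s_j,x)\in F\ \text{ for }j=1,2,3\}
\]
has measure greater than $1-\varepsilon$. Put $p=\one_{\Omega_0}$.

Suppose that $\Gamma$ satisfies (L). We have $v_g^*v_h=v_{g^{-1}h}\theta_n(g,g^{-1}h,\cdot)$ and $\theta_n\to1$ pointwise. Hence $\|pv_g^*v_hp-pv_{g^{-1}h}p\|_2\to0$. It follows that $\Phi(u_g)=(pv_gp)_n$ defines a u.c.p.\ map into the ultraproduct of the algebras $pM_np$, taken with their normalized traces. Clearly $\tau_\omega\Phi=\tau_\Gamma$. Let $\varphi_n$ be given by Proposition~\ref{prop:lift} for the set $F$, and let $(\K_n,\pi_n,\xi_n)$ be its dilation \eqref{eq:dilation}.

Disintegrate $\K_n=\int_\Omega^\oplus\K_{n,y}\,dm(y)$ over the right action of $L^\infty(\Omega)$. By \eqref{eq:dilation}, $\|\xi_n(y)\|=\one_{\Omega_0}(y)$. The unitary $\eta\mapsto\pi_n(g)\eta v_g^*$ is given by a field of unitaries $W_n(g,y):\K_{n,y}\to\K_{n,gy}$. On a $\Gamma$-invariant conull set these satisfy
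\begin{equation}\label{eq:field}
W_n(g,hy)W_n(h,y)=\theta_n(g,h,y)\,W_n(gh,y).
\end{equation}
Put $\Theta_n(g,y)=\langle W_n(g,y)\xi_n(y),\xi_n(gy)\rangle$. Its modulus is at most $\one_{\Omega_0\cap g^{-1}\Omega_0}(y)$, and for $g\in F$,
\[
\lim_\omega\int_\Omega\Theta_n(g,y)\,dm(y)=\lim_\omega\Tr(\varphi_n(u_g)v_g^*)=\Tr(pv_gpv_g^*)=m(\Omega_0\cap g^{-1}\Omega_0).
\]
So for $g\in F$, the function $\Theta_n(g,\cdot)$ tends to $1$ in measure on $\Omega_0\cap g^{-1}\Omega_0$ along $\omega$.

Finally, we transport these fields to $L$. The map $x\mapsto\bar x$ pulls $m$-null sets back to null sets, so we may form $\int_D^\oplus\K_{n,\bar x}\,dx$. On this space, define
\[
(\sigma_n(l)\eta)(l\cdot x)=z_n(l,x)\,W_n(\gamma(l,x),\bar x)\,\eta(x).
\]
By \eqref{eq:phase} and \eqref{eq:field}, $\sigma_n$ is a $\vartheta_n$-representation. The vector $\eta_n(x)=\xi_n(\bar x)$ satisfies $1-\varepsilon\le\|\eta_n\|^2\le1$, and
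\[
\langle\sigma_n(s_j)\eta_n,\eta_n\rangle=\int_Dz_n(s_j,x)\,\Theta_n(\gamma(s_j,x),\bar x)\,dx .
\]
The integrand has modulus at most $1$, and it tends to $1$ in measure on $D_0$ along $\omega$. Hence $\lim_\omega\|\sigma_n(s_j)\eta_n-\eta_n\|^2\le4\varepsilon$ for $j=1,2,3$. By the choice of $\varepsilon$, this contradicts Lemma~\ref{lem:affine}.
\end{proof}

\section{Lattices of higher rank}\label{sec:lattices}

\begin{theorem}\label{thm:main}
For $1\le j\le r$, let $\mathbf G_j$ be a connected semisimple algebraic group over a local field $k_j$, and assume that $\sum_j\rank_{k_j}\mathbf G_j\ge2$. Let $\Gamma$ be any lattice in $G=\prod_j\mathbf G_j(k_j)$. Then $C^*(\Gamma)$ does not locally embed into $C^*(\F_\infty)$, that is,
\[
d_f(C^*(\Gamma))=\infty .
\]
In particular, $C^*(\Gamma)$ fails the LLP.
\end{theorem}

\begin{proof}
A finitely generated subgroup of $\Gamma$ embeds in a finite product of finitely generated linear groups, so it is residually finite by Malcev's theorem. Hence $\Gamma$ has the factorization property, and it suffices to show that $\Gamma$ does not satisfy (L).

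By \cite[Th\'eor\`eme~7.2]{BT}, each $\mathbf G_j$ contains a split semisimple $k_j$-subgroup of rank $\rank_{k_j}\mathbf G_j$. The union of the root systems of these subgroups is a reduced root system of rank at least two. Unless it is of type $A_2$, it contains two roots $a\ne\pm b$ such that neither $a+b$ nor $a-b$ is a root. Indeed, in types $B_2$ and $G_2$ one takes a long root and a root orthogonal to it, and in all other cases two non-adjacent simple roots.

Such a pair gives homomorphisms $\SL_2(k)\to G$ and $\SL_2(k')\to G$ with commuting images, where $k$ and $k'$ are among the $k_j$. They come from finite morphisms of algebraic groups, so they are proper. Their images are therefore closed and nonamenable, and Corollary~\ref{cor:commuting}(i) applies.

In type $A_2$ we obtain instead a proper homomorphism $\SL_3(k)\to G$ with central kernel. It is injective on the standard subgroup $k^2\rtimes\SL_2(k)$, and Theorem~\ref{thm:affine} applies.
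\end{proof}

Over nonarchimedean fields, the rank condition is also necessary.

\begin{corollary}
Let $\Gamma$ be a lattice in $G=\prod_j\mathbf G_j(k_j)$, where the $\mathbf G_j$ are connected and semisimple and all the $k_j$ are nonarchimedean. The following are equivalent.
\begin{enumerate}
\item $C^*(\Gamma)$ has the LLP.
\item $C^*(\Gamma)$ locally embeds into $C^*(\F_\infty)$.
\item $\sum_j\rank_{k_j}\mathbf G_j\le1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only (iii)$\Rightarrow$(i) remains to be shown. Under (iii), $G$ is compact or acts properly on a tree. So every finitely generated subgroup of $\Gamma$ is virtually free, and its full $C^*$-algebra has the LLP \cite[Remark~1.2]{ISW}. By Kirchberg's criterion \cite{Kirchberg}, the LLP is the equality of the minimal and maximal norms on $C^*(\Gamma)\odot\B(\ell_2)$. This equality can be tested on finitely generated subgroups.
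\end{proof}

\begin{remark}
All the examples of \cite{Roydor} are recovered. The group $\Z^2\rtimes\SL_2(\Z)$ is a lattice in $\R^2\rtimes\SL_2(\R)$, so Theorem~\ref{thm:affine} applies to it. The groups $\SL_3(\Z)$ and $\SL_3(\F_p[t])$ fall under Theorem~\ref{thm:main}, and each of Thom's groups contains one of them. This includes $\SL_3(\F_2[t])$, which is left out in \cite[Remark~4.5]{Roydor} and \cite[Corollary~B]{ISW}. For lattices in $\SL_3(\R)$, failure of the stronger \emph{global} lifting property was obtained in \cite{ISW} by measure equivalence. That argument needs no QWEP hypothesis, but it does not reach the LLP.
\end{remark}

\section{Amalgams and lattices of rank one}\label{sec:rankone}

The cocycle $\vartheta_\chi$ twists one side of an amalgam by a character of the amalgamated subgroup. The same device works for other amalgams, and it reaches some lattices of rank one.

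\begin{theorem}\label{thm:amalgam}
Let $H=H_1*_NH_2$, where $H_1,H_2$ are countable hyperlinear groups and $N$ is amenable with infinite abelianization. If both pairs $(H_i,N)$ have relative property $(T)$, then $H$ does not satisfy \textup{(L)}.
\end{theorem}

\begin{proof}
Choose nontrivial characters $\chi_n$ of $N$ tending pointwise to $1$. Let $\lambda_i$ be the regular representation of $H_i$. Form the amalgamated free product $M_n=LH_1*_{LN}LH_2$ using the identification $\lambda_1(a)=\chi_n(a)\lambda_2(a)$ for $a\in N$. It is QWEP by Lemma~\ref{lem:qwep}. In the ultraproduct of the $M_n$, the representations $\lambda_1$ and $\lambda_2$ agree on $N$. They therefore define a $*$-homomorphism $\Phi$ on $C^*(H)$, and freeness gives $\tau_\omega\Phi=\tau_H$.

By \cite{Jolissaint}, there are finite sets $F_i\subset H_i$ and $\delta>0$ such that, in any unitary representation of $H_i$, every $(F_i,\delta)$-invariant unit vector lies within $1/2$ of the space of $N$-invariant vectors. Suppose that $H$ satisfies (L). Apply Proposition~\ref{prop:lift} with $F=F_1\cup F_2$, and take the dilations \eqref{eq:dilation}. The formula
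\[
\sigma_{i,n}(h)\eta=\pi_n(h)\,\eta\,\lambda_i(h)^*\qquad(h\in H_i)
\]
defines a unitary representation of $H_i$, and $\lim_\omega\langle\sigma_{i,n}(h)\xi_n,\xi_n\rangle=1$ for $h\in F_i$. So for some $n$, the unit vector $\xi_n$ lies within $1/2$ of the fixed spaces of both $\sigma_{1,n}(N)$ and $\sigma_{2,n}(N)$. But $\sigma_{2,n}=\chi_n\sigma_{1,n}$ on $N$, so these two spaces are orthogonal. This is impossible.
\end{proof}

We shall use the virtual amalgamation theorem of Mart\'inez-Pedroza and Sisto \cite{MS}, which reads as follows. Let $Q,Q'$ be relatively quasiconvex subgroups of a relatively hyperbolic group $\Gamma$, with $Q\cap Q'$ separable. Assume that for each maximal parabolic subgroup $P$, one of $Q\cap P$ and $Q'\cap P$ contains the other. Then there are finite index subgroups $Q_1\le Q$ and $Q_2\le Q'$ such that $Q_1*_{Q_1\cap Q_2}Q_2\to\Gamma$ is injective.

\begin{theorem}\label{thm:rankone}
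Let $\Gamma$ be a lattice in $F_4^{-20}$, or a non-uniform lattice in $\Sp(n,1)$ with $n\ge3$. Then $d_f(C^*(\Gamma))=\infty$.
\end{theorem}

\begin{proof}
The lattice $\Gamma$ is arithmetic \cite{Corlette,GS} and residually finite. We may pass to a subgroup of finite index, so we assume that $\Gamma$ is a neat arithmetic subgroup of an algebraic group $\mathbf G$. It is hyperbolic relative to its cusp subgroups, if there are any. We construct two totally geodesic quaternionic hyperbolic planes $Y,Y'$ in the symmetric space. Their stabilizers in $\mathbf G$ will be defined over the same number field as $\mathbf G$. We denote their stabilizers in $\Gamma$ by $Q,Q'$.

First let $\Gamma$ be non-uniform in $\Sp(n,1)$. Then $\mathbf G$ is the unitary group of an isotropic hermitian form $h$ over a definite quaternion algebra over $\Q$. Write $h=h_1\perp h_2$ with $h_1$ isotropic of rank $3$, and let $Y$ be the plane defined by $h_1$. An isotropic line of $h_1$ gives a cusp point $\infty\in\partial Y$. By neatness, its stabilizer $P$ in $\Gamma$ is a lattice in the Heisenberg group $\mathbb H^{n-1}\times\operatorname{Im}\mathbb H$. The plane $Y$ corresponds to the subgroup $U_1=(\mathbb H\oplus0)\times\operatorname{Im}\mathbb H$, and $Q\cap P=U_1\cap P$.

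Since $n\ge3$, there is $t\in P$ whose horizontal part is nonzero and lies in $0\oplus\mathbb H^{n-2}$. Put $Y'=tY$. As $t\notin U_1$, we have $\partial Y\cap\partial Y'=\{\infty\}$. As $t$ centralizes $U_1$, we have $Q\cap Q'=Q\cap P=Q'\cap P$. This group is infinite and nilpotent.

Now let $\Gamma<F_4^{-20}$. Then $\mathbf G$ is the automorphism group of an Albert algebra over a totally real number field $K$. Over a number field such an algebra is reduced. That is, it is the algebra $H_3(C,q)$ of $3\times3$ matrices over an octonion algebra $C$ that are hermitian for a ternary quadratic form $q$; see \cite[Chapters~5 and~7]{SV}. Choose a quaternion subalgebra $C_0\subset C$. At the noncompact place, the stabilizer of $H_3(C_0,q)$ is locally isomorphic to $\Sp(2,1)\times\Sp(1)$, and it is the stabilizer of a plane $Y$. It contains $\mathrm{SO}(q)$. Hence $Q$ contains a nontrivial transvection $\gamma$ along a geodesic $c\subset Y$.

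The centralizer of $\gamma$ in $F_4^{-20}$ is $\R\times\mathrm{Spin}(7)$, where the factor $\R$ preserves $Y$. The group $\mathrm{Spin}(7)$ acts on the normal space $\mathbb O\oplus\operatorname{Im}\mathbb O$ of $c$ by the spin and vector representations. The part of this space tangent to $Y$ is $\mathbb H\oplus\operatorname{Im}\mathbb H$. Some element of $\mathrm{Spin}(7)$ moves $\mathbb H$ to $\mathbb H^\perp$, namely multiplication by a unit imaginary octonion orthogonal to $\mathbb H$. Some element moves $\operatorname{Im}\mathbb H$ to an orthogonal $3$-plane. By analyticity, the elements that move both subspaces to subspaces meeting them trivially form a dense open set. Real approximation \cite[Theorem~7.7]{PR} therefore gives a $K$-point $z$ of the centralizer with $Y\cap zY=c$. Put $Y'=zY$. Then $Q\cap Q'$ contains $\gamma$ and preserves $c$, so it is infinite cyclic. Moreover, $\partial Y\cap\partial Y'$ consists of the two endpoints of $c$, which are not cusp points.

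In both cases $Q$ and $Q'$ are lattices in the stabilizers of $Y$ and $Y'$. So they have property $(T)$ and are geometrically finite, hence relatively quasiconvex \cite{Hruska}. Their intersection is cut out of $\Gamma$ by polynomial equations. It is thus closed in the congruence topology, and in particular separable. If a cusp subgroup meets both $Q$ and $Q'$ nontrivially, then its fixed point lies in $\partial Y\cap\partial Y'$. This occurs only for the group $P$ of the first case, where $Q\cap P=Q'\cap P$.

By \cite{MS}, $\Gamma$ contains an amalgam $Q_1*_NQ_2$ of two residually finite Kazhdan groups over an infinite, finitely generated nilpotent group $N$. Such an $N$ has infinite abelianization. By Theorem~\ref{thm:amalgam}, the amalgam does not satisfy (L), and hence neither does $\Gamma$.
\end{proof}

\begin{remark}\label{rem:open}
The uniform lattices in $F_4^{-20}$ are word hyperbolic, so $d_f(C^*(\Gamma))=\infty$ occurs for linear hyperbolic groups. We do not know whether an infinite Kazhdan group can have the LLP \cite[Question~1.9]{FFW}. Among lattices in simple Lie groups with property $(T)$ and trivial centre, the cases left open are the uniform lattices in $\Sp(n,1)/\{\pm1\}$, $n\ge2$, and the non-uniform lattices in $\Sp(2,1)/\{\pm1\}$. The construction above cannot treat them. In quaternionic hyperbolic space, two quaternionic planes that share a geodesic share a whole quaternionic line, and for $n=2$ there is only one plane.
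\end{remark}

\end{document}
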